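\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\M}{\mathcal{M}}
\newcommand*{\dif}{\,\mathrm{d}}
\newcommand*{\inv}{^{-1}}
\newcommand*{\ol}[1]{\overline{#1}}

\begin{document}
\title{Return times theorem for amenable groups beyond duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the return times theorem for all pairs of exponents $p,q>1$, and in Orlicz classes close to $L^{1}$, for actions of arbitrary locally compact second countable amenable groups.
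It holds along every strong F\o{}lner sequence whose temperedness constant is close to $1$, and along balls in groups of polynomial growth.
The proof uses a moment estimate and a regularity lemma in place of time-frequency analysis.
\end{abstract}
\maketitle
\allowdisplaybreaks

\section{Introduction}
One says that the return times theorem holds for the pair $(L^{p},L^{q})$ if, given an ergodic system $(X,T)$ and $f\in L^{p}(X)$, almost every $x\in X$ has the following property: for every system $(Y,S)$ and every $g\in L^{q}(Y)$ the averages
\[
\frac1N\sum_{n=1}^{N}f(T^{n}x)g(S^{n}y)
\]
converge for a.e.\ $y$.
Bourgain proved this for bounded functions \cite{BFKO}, and the range $1/p+1/q\leq1$ follows from H\"older's inequality and the maximal ergodic theorem.
Ornstein and Weiss \cite{OW} carried his theorem over to a class of discrete amenable groups.
Zorin-Kranich \cite[Theorem 1.3]{ZK} proved it for bounded functions along every tempered strong F\o{}lner sequence in a locally compact second countable (lcsc) amenable group.

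Outside the H\"older range the problem is harder, because $g$ may depend on $x$.
For $\Z$-actions, Demeter, Lacey, Tao and Thiele \cite{DLTT} obtained $p>1$, $q\geq2$, and Demeter \cite{Dem} obtained $p,q>1$ with $1/p+1/q<3/2$.
Both proofs use time-frequency analysis.
The theorem is false for $(L^{1},L^{1})$ \cite{ABM}.
We know of no earlier result beyond the H\"older range for non-commutative groups.

Here we obtain all exponents $p,q>1$ in every lcsc amenable group.
From now on $G$ is a lcsc group, $|\cdot|$ is a left Haar measure, and $\E_{h\in F}$ is the Haar average over $F$.
A \emph{system} is a standard probability space with a measurable measure-preserving $G$-action.
Functions are real-valued, measurable and defined everywhere.
The constants implied by $\lesssim$ and $O(\cdot)$ are absolute.

\begin{definition}
A sequence $(P_{m})$ of nonnull compact subsets of $G$ is \emph{tight} if
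\[
|P_{m}\cup P_{m-1}\inv P_{m}|\leq 1.01\,|P_{m}|\quad\text{for all }m\geq2.
\]
It \emph{dominates} a sequence $(F_{n})$ if, for some constant $C$, all but finitely many $F_{n}$ are contained in a set $P_{m}$ with $|P_{m}|\leq C|F_{n}|$.
\end{definition}

Most of the article is devoted to the following maximal inequality.

\begin{theorem}
\label{thm:max}
Let $(P_{m})$ be tight and $0<\alpha,\beta\leq1$.
Let $X$ be a system and $f:X\to[0,1]$ with $\int f\leq\alpha$.
Then
\[
\int_{X}\Big(\sup_{Y,g}\int_{Y}\sup_{m}\E_{h\in P_{m}}f(hx)g(hy)\dif y\Big)\dif x
\lesssim\alpha\beta\log^{11}\frac{2}{\alpha\beta},
\]
where the first supremum is over all systems $Y$ and all $g:Y\to[0,1]$ with $\int g\leq\beta$.
\end{theorem}

Combining it with the bounded case from \cite{ZK} gives our main result.

\begin{theorem}
\label{thm:rtt}
Let $(F_{n})$ be a tempered strong F\o{}lner sequence in $G$ that is dominated by a tight sequence.
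Let $X$ be an ergodic system and $f\in L\log^{11}L(X)$.
Then there is a set $\tilde X\subset X$ of full measure such that for every $x\in\tilde X$, every system $Y$ and every $g\in L\log^{13}L(Y)$ the limit
\[
\lim_{n\to\infty}\E_{h\in F_{n}}f(hx)g(hy)
\]
exists for a.e.\ $y\in Y$.
In particular, this holds for $f\in L^{p}(X)$ and $g\in L^{q}(Y)$ whenever $p,q>1$.
\end{theorem}

The hypothesis holds for every $C$-tempered strong F\o{}lner sequence with $C<1.01$, hence for a subsequence of every strong F\o{}lner sequence.
It also holds for the full sequence of word balls in any compactly generated group of polynomial growth, and for the cubes $[1,n]^{d}$ in $\Z^{d}$; see Section~\ref{sec:folner}.
We have not been able to decide whether the domination hypothesis can be omitted for tempered sequences with large constants.
The powers of the logarithm are not optimized, but by \cite{ABM} they cannot both be removed.

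The proof has two parts.
We first bound the maximal function, with a logarithmic loss, when a typical point of $Y$ is used at only few scales.
We then reduce to that situation by a sequence of approximations with summable errors.
Alves and Grafakos \cite{AG} use a division of this kind in their recent proof of the full range of bounds for the bilinear maximal function on $\R$.
Their tools are Fourier analysis and the Kelley--Meka argument.
Our first part instead estimates high moments of a dual function on $X$, in the spirit of C\'ordoba and Fefferman \cite{CF}, by means of a weighted inequality of Fefferman--Stein type \cite{FS}.
Our second part uses an energy increment argument, as in the regularity lemmas of \cite{FK,Tao}, and counts jumps of Hilbert space valued martingales, as in Bourgain's multi-frequency lemma \cite{Bou}.

\section{Background and tools}
\subsection{F\o{}lner sequences and convolution products}
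\label{sec:folner}
A sequence $(F_{n})$ of nonnull compact sets is a \emph{strong F\o{}lner sequence} if $|K\inv F_{n}\cap K\inv(G\setminus F_{n})|=o(|F_{n}|)$ for all compact $K$.
It is \emph{$C$-tempered} if $|\cup_{i<n}F_{i}\inv F_{n}|<C|F_{n}|$ for all $n$.
Strong F\o{}lner sequences exist in all lcsc amenable groups, and they satisfy $|KF_{n}\Delta F_{n}|=o(|F_{n}|)$ for nonempty compact $K$ \cite[\S2.1]{ZK}.
Thus each of them has a $C$-tempered subsequence for any $C>1$.
If $C<1.01$, then a tail of such a sequence is tight, since $|F_{n}\setminus F_{1}\inv F_{n}|=o(|F_{n}|)$.

If $G$ has polynomial growth and $U$ is a compact symmetric generating neighborhood of the identity, then $|U^{n}|\sim cn^{d}$ for some $c>0$ and $d\geq0$ \cite[Theorem 1.1]{Bre}.
So $(U^{n})$ is a tempered strong F\o{}lner sequence, and it is dominated by $(U^{L^{m}})_{m}$, which is tight for large $L$.
In $\Z^{d}$ the latter sequence also dominates the cubes $[1,n]^{d}$.

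We will replace tight sequences by convolution products.
Let $\mu_{1},\mu_{2},\dots$ be absolutely continuous, compactly supported probability measures on $G$, and let $\mu_{n}=\delta_{e}$ for $n\leq0$.
Write
\[
\sigma_{i,n}=\mu_{i+1}*\dots*\mu_{n},\qquad\sigma_{n}=\mu_{1}*\dots*\mu_{n},
\]
where empty products equal $\delta_{e}$.
Let $S_{n}$ be the union of the supports of the $\sigma_{j,i}$, $j\leq i\leq n$, and of their inverses.
We call $(\mu_{n})$ \emph{absorbing} if, in the total variation norm,
\[
\|\delta_{h}*\mu_{n+1}-\mu_{n+1}\|\leq1/4\quad\text{for all }n\text{ and }h\in S_{n}.
\]
In this case
\begin{equation}
\label{eq:inv}
\|\delta_{h}*\sigma_{j,n}-\sigma_{n}\|\lesssim2^{i-n}\quad\text{for }j\leq i\leq n,\ h\in S_{i}.
\end{equation}
Indeed, for $l\geq i$ the measure $\tau_{l}=\delta_{h}*\sigma_{j,l}-\sigma_{l}$ has total mass zero and is supported in $S_{l}^{2}$.
Hence $\tau_{l+1}=\int(\delta_{s}*\mu_{l+1}-\mu_{l+1})\dif\tau_{l}(s)$ has norm at most $\|\tau_{l}\|/2$.
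By the triangle inequality, \eqref{eq:inv} also holds for $h\in S_{i}^{2}$.

\begin{lemma}
\label{lem:absorb}
Let $(P_{n})$ be tight and let $\nu_{n}$ be the normalized Haar measure on $P_{n}$.
Then there is an absorbing sequence with $\nu_{n}\leq3\sigma_{n}$ for all $n$.
\end{lemma}
\begin{proof}
Let $\mu_{1}=\nu_{1}$, and for $n\geq2$ let $\mu_{n}$ be the normalized Haar measure on $P_{n}\cup P_{n-1}\inv P_{n}$.
The function $\ell_{n}(h)=\|\delta_{h}*\mu_{n}-\mu_{n}\|$ is symmetric and subadditive.
For $h\in P_{n-1}\inv$ both $\nu_{n}$ and $\delta_{h}*\nu_{n}$ are within $0.02$ of $\mu_{n}$, so $\ell_{n}(h)\leq0.04$.
On the other hand, $\ell_{n}(h)\leq1/4$ implies $\|\delta_{h}*\nu_{n}-\nu_{n}\|<2$ and therefore $h\in P_{n}P_{n}\inv$.

Suppose that $\ell_{n}\leq1/4$ on $S_{n-1}$, as is the case for $n=1$.
Then $S_{n-1}\subset P_{n}P_{n}\inv$, and $\mu_{n}$ is supported in $P_{n}P_{n}\inv P_{n}$.
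So every element of $S_{n}$ is a product of at most five elements of $P_{n}\cup P_{n}\inv$, and $\ell_{n+1}\leq0.2$ on $S_{n}$.
By induction the sequence is absorbing.

It follows that $\|\sigma_{n}-\mu_{n}\|\leq1/4$, so $\sigma_{n}(P_{n})\geq1/2$.
Since $\delta_{h}*\mu_{n+1}\geq\nu_{n+1}/1.01$ for $h\in P_{n}$, we get $\sigma_{n+1}\geq\nu_{n+1}/3$.
\end{proof}

For the rest of the article we fix an absorbing sequence.
On any measurable $G$-space $Z$ put
\[
A_{n}\Gamma(z)=\int\Gamma(hz)\dif\sigma_{n}(h),\qquad
A_{n}^{*}\Gamma(z)=\int\Gamma(h\inv z)\dif\sigma_{n}(h),
\]
and $M_{L}\Gamma=\max_{1\leq n\leq L}A_{n}|\Gamma|$, $M\Gamma=\sup_{L}M_{L}\Gamma$.
Empty maxima are zero, and products of $G$-spaces carry the diagonal action.
By \eqref{eq:inv},
\begin{equation}
\label{eq:smooth}
\|A_{n}^{*}c(h\,\cdot)-A_{n}^{*}c\|\lesssim2^{i-n}\|c\|\quad\text{for }i\leq n,\ h\in S_{i}^{2}.
\end{equation}
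This holds in the supremum norm and, on a system, also in the $L^{1}$ norm.

\subsection{Martingales}
We use the path space familiar from Rota's theorem \cite{Rot}.
Fix a large integer $N'$ and independent random elements $a_{n}$ with laws $\mu_{n}$, $n\leq N'$.
Put
\[
\xi_{n}=a_{1}\cdots a_{n},\qquad\xi=\xi_{N'},\qquad z_{n}=\xi_{n}\inv z\quad(z\in Z).
\]
For a function $\Theta(z,a)$ let $\ol\Theta(z)$ be its average over $a=(a_{n})$.
We say that $\Theta$ has \emph{level $n$} if it depends only on $z_{n},a_{n+1},\dots,a_{N'}$.
It then has all lower levels as well.
Moreover, $\ol\Theta=A_{n}^{*}c$ for a function $c$ with $\inf\Theta\leq c\leq\sup\Theta$, so \eqref{eq:smooth} applies to $\ol\Theta$.

Let $E_{n}\Theta$ be the function of level $n$ obtained by integrating out $a_{1},\dots,a_{n}$ while $z_{n},a_{n+1},\dots,a_{N'}$ stay fixed.
On a system the map $(z,a)\mapsto(z_{n},a)$ preserves the product measure.
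So in this case the $E_{n}$ are the conditional expectations of a decreasing filtration.

On any $G$-space we have the pointwise bound
\begin{equation}
\label{eq:cond}
|A_{n}\ol\Theta-A_{n}\ol{E_{i}\Theta}|\lesssim2^{i-n}\sup|\Theta|\quad\text{for }i\leq n.
\end{equation}
To see this, use \eqref{eq:inv} to replace $h$ by $\xi_{i}h$ in $\int\Theta(hz,a)\dif\sigma_{n}(h)$.
The average of $\Theta(\xi_{i}hz,a)$ over $a$ does not change when $\Theta$ is replaced by $E_{i}\Theta$.

\subsection{Covering lemmas}
As in Lindenstrauss' covering lemma \cite{Lin}, we make selections in descending order of scale.
The overlap is controlled as follows.
Let $n$ run through a finite $k$-separated set, let $0\leq c_{n}\leq1$, and let $u_{n}=A_{n}^{*}c_{n}$.
Suppose that $\sum_{m>n}u_{m}\leq t$ on $\{c_{n}>0\}$ for every $n$.
Then everywhere
\begin{equation}
\label{eq:overlap}
\sum_{n}u_{n}\leq t+\max_{n}u_{n}+O(2^{-k}).
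\end{equation}
Indeed, if $n$ is the least index with $u_{n}(z)>0$, then $c_{n}(hz)>0$ for some $h\in S_{n}^{2}$, and \eqref{eq:smooth} gives $\sum_{m>n}u_{m}(z)\leq t+O(2^{-k})$.
The same argument works for $u_{n}=A_{n}^{*}A_{n}c_{n}$.

\begin{lemma}
\label{lem:weak}
On every $\sigma$-finite measure-preserving $G$-space, $M$ and $\Gamma\mapsto\sup_{n\geq1}A_{n}^{*}A_{n}|\Gamma|$ have weak type $(1,1)$ with an absolute constant.
\end{lemma}
\begin{proof}
Let $\Gamma\geq0$ and $\lambda>0$.
For $n=L,\dots,1$ define
\[
Z_{n}=\Big\{A_{n}\Gamma>\lambda,\ \sum_{m>n}u_{m}\leq1\Big\},\qquad u_{n}=A_{n}^{*}1_{Z_{n}}.
\]
By \eqref{eq:overlap} we have $U=\sum u_{n}\lesssim1$, so $\lambda\sum|Z_{n}|\leq\int U\Gamma\lesssim\int\Gamma$.
Since $\{M_{L}\Gamma>\lambda\}\subset\{U>1\}\cup\bigcup Z_{n}$ and $\int U=\sum|Z_{n}|$, the first claim follows.
For the second, replace both $A_{n}$ and $A_{n}^{*}$ by $A_{n}^{*}A_{n}$.
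\end{proof}

In particular, on a system $\|(M\Gamma^{2})^{1/2}\|_{3/2}\lesssim\|\Gamma\|_{2}$, and $M$ is bounded on $L^{3/2}$.
We also need a weighted version.

\begin{lemma}
\label{lem:weighted}
Let $Z$ be a system, $0\leq\kappa\leq1$, and
$\kappa^{\sharp}=\max_{1\leq n\leq L}\max(A_{n}^{*}\kappa,A_{n}^{*}A_{n}\kappa)$.
Then for bounded $\Gamma\geq0$ and integers $k\geq1$
\[
\int\kappa\min(1,M_{L}\Gamma)\lesssim k^{3}\int\Gamma\cdot(\kappa^{\sharp}+2^{-k})+2^{-k}\int\kappa.
\]
\end{lemma}
\begin{proof}
Suppose first that $\kappa^{\sharp}\leq t$ on $\{\Gamma>0\}$, where $t\geq2^{-k}$, and restrict $n\in[1,L]$ to a residue class modulo $2k$.
We claim that
\begin{equation}
\label{eq:level}
\int_{\{\max_{n}A_{n}\Gamma>\lambda\}}\kappa\lesssim\frac t\lambda\int\Gamma.
\end{equation}
In descending order define $Z_{n}=\{A_{n}\Gamma>\lambda,\ \sum_{m>n}u_{m}\leq t\}$ and $u_{n}=A_{n}^{*}(\kappa1_{Z_{n}})$, and let $U=\sum u_{n}$.
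By \eqref{eq:overlap} we have $U\lesssim t$ on $\{\Gamma>0\}$.
Hence
\[
\int U=\sum_{n}\int_{Z_{n}}\kappa\leq\frac1\lambda\int U\Gamma\lesssim\frac t\lambda\int\Gamma.
\]
It remains to consider points $z$ with $A_{n}\Gamma(z)>\lambda$ and $\sum_{m>n}u_{m}(z)>t$ for some $n$.
For such $z$ there is $h\in S_{n}$ with $\kappa^{\sharp}(hz)\leq t$.
By \eqref{eq:smooth}, for every $m>n$ in the residue class $z$ lies in
\[
\Omega_{m}=\{A_{m-k}^{*}A_{m-k}\kappa\leq Ct\},
\]
with $C$ absolute.
So these points have $\kappa$-measure at most $t\inv\sum_{m}\int_{\Omega_{m}}\kappa u_{m}$.
Put $j=m-k$ and $\Omega'=\{A_{j}\kappa\leq2Ct\}$.
Markov's inequality gives $A_{j}^{*}1_{\Omega'}\geq1/2$ on $\Omega_{m}$, so
\[
1_{\Omega_{m}}u_{m}\leq2A_{j}^{*}(1_{\Omega'}u_{m})+2\int|u_{m}-u_{m}(h\inv\cdot)|\dif\sigma_{j}(h).
\]
Integrating against $\kappa$ and using the $L^{1}$ form of \eqref{eq:smooth}, we get $\int_{\Omega_{m}}\kappa u_{m}\lesssim t\int u_{m}$.
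This proves \eqref{eq:level}.

In general, split $\Gamma$ into $k+1$ pieces according to the dyadic size of $\max(\kappa^{\sharp},2^{-k})$.
Apply \eqref{eq:level} with $\lambda/(k+1)$ to each piece and each residue class.
This gives
\[
\int_{\{M_{L}\Gamma>\lambda\}}\kappa\lesssim\frac{k^{2}}\lambda\int\Gamma\cdot(\kappa^{\sharp}+2^{-k}).
\]
Now integrate over $\lambda\in[2^{-k},1]$.
\end{proof}

The next lemma is what allows $g$ to depend on $x$.
Its point is that $\Gamma_{b}$ may depend on the translation $b$ in an arbitrary way.

\begin{lemma}
\label{lem:key}
Let $W,Y$ be systems, $H,\gamma:W\to[0,1]$ and $m,k\geq1$.
Let $\Gamma_{b}(w,y)\geq0$ be a bounded function on $G\times W\times Y$ with $\int\Gamma_{b}(w,y)\dif y\leq\gamma(w)$ for all $b,w$.
Then
\begin{multline*}
\iiint H(w)\min\big(1,M_{m-k}\Gamma_{b}(bw,y)\big)\dif y\dif w\dif\sigma_{m}(b)\\
\lesssim k^{4}\int H\,A_{m}\gamma+k^{4}2^{-k}\Big(\int H+\sup_{b}\iint\Gamma_{b}\Big).
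\end{multline*}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:weighted} on $W\times Y$ with $L=m-k$ and $\kappa_{b}(w)=H(b\inv w)$.
Up to admissible errors, the left-hand side is bounded by a multiple of
\begin{equation}
\label{eq:key-main}
k^{3}\int\gamma(w)\int(\kappa_{b}^{\sharp}(w)-2^{-k})_{+}\dif\sigma_{m}(b)\dif w.
\end{equation}
Fix $w$ and consider $\zeta(b)=H(b\inv w)$ as a function on $G$, with $G$ acting by left translation.
Then $\kappa_{b}^{\sharp}(w)=\max_{B}B\zeta(b)$, where $B$ runs through the operators $A_{n}$ and $A_{n}^{*}A_{n}$, $1\leq n\leq L$.
Each of them is the average against a probability measure $\nu_{B}$ on $S_{n}^{2}$.
For a set $P\subset G$ of finite measure, Lemma~\ref{lem:weak} applied to $\zeta1_{P}$ and Markov's inequality give
\[
\lambda\,|P\cap\{\max_{B}B\zeta>\lambda\}|\lesssim\int_{P}\zeta+\sum_{B}\int\Big(\int_{hP\setminus P}\zeta\Big)\dif\nu_{B}(h).
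\]
Integrate this over the superlevel sets $P$ of the density of $\sigma_{m}$.
We obtain
\[
\lambda\,\sigma_{m}\{\max_{B}B\zeta>\lambda\}\lesssim\int\zeta\dif(\sigma_{m}+\tau),\qquad
\tau=\sum_{B}\int(\delta_{h}*\sigma_{m}-\sigma_{m})_{+}\dif\nu_{B}(h).
\]
The measure $\tau$ is independent of $w$ and has mass $O(2^{-k})$ by \eqref{eq:inv}.
Integrating over $\lambda\in[2^{-k},1]$ shows that \eqref{eq:key-main} is $O(k^{4}\int\gamma A_{m}^{*}H+k^{4}2^{-k}\int H)$.
\end{proof}

\section{Maximal inequality for amenable groups}
Fix $N$; no estimate will depend on it.
A \emph{weight} is a sequence $\omega=(\omega_{n})_{n=1}^{N}$ of bounded functions on $G$.
For a function $f$ on $X$, let $f_{x}$ be the weight all of whose terms are $h\mapsto f(hx)$.
A \emph{$k$-cutoff} on a system $Y$ is a sequence
\[
\chi_{n}=A_{n-k}^{*}c_{n}\quad(1\leq n\leq N),\qquad0\leq c_{n}\leq1,\qquad\sum_{n}\int c_{n}\leq2^{k}.
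\]
Write $T_{n}^{\omega}g(y)=\int\omega_{n}(h)g(hy)\dif\sigma_{n}(h)$ and define the seminorms
\[
\M_{\beta}(\omega)=\sup_{Y,g}\int\max_{n}|T_{n}^{\omega}g|,\qquad
\M_{\beta}^{k}(\omega)=\sup_{Y,g,\chi}\int\max_{n}|T_{n}^{\omega}(g\chi_{n})|.
\]
Here $Y,g$ are as in Theorem~\ref{thm:max} and $\chi$ runs through the $k$-cutoffs.
Note that $\M_{\beta}\leq\M_{\beta}^{k}$ if $2^{k}\geq N$.

Both seminorms are suprema of continuous functions on the separable space $\prod_{n}L^{1}(\sigma_{n})$, so they are suprema of countable subfamilies.
Hence they are measurable along any measurable family of weights indexed by $x\in X$.
Taking the product of countably many systems, we can attain them up to an arbitrarily small error with a single system $Y$ and with $g^{x},\chi_{n}^{x}$ jointly measurable in $x$ and $y$.
We linearize the maximum over $n$ by jointly measurable functions $H_{n}^{x}(y)$ with $\sum_{n}|H_{n}^{x}|\leq1$.

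\subsection{Few scales}
\begin{proposition}
\label{prop:few}
Let $f,\alpha,\beta$ be as in Theorem~\ref{thm:max}, $k\geq1$, and $\ell=k+\log(2/\alpha\beta)$.
Then
\[
\int\M_{\beta}^{k}(f_{x})\dif x\lesssim\alpha\beta\ell^{11}.
\]
\end{proposition}
\begin{proof}
Let $d=\lceil\ell\rceil$ and let $K$ be a large absolute multiple of $d^{2}$.
At the cost of a factor $K$ we restrict all scales to one residue class modulo $K$.
Choose $g^{x}$, $\chi_{n}^{x}$ and $H_{n}^{x}\geq0$ as above and put $g_{n}^{x}=g^{x}\chi_{n}^{x}$.
On the path space over $X$ define
\[
D_{n}(x,a)=\int H_{n}^{x_{n}}(y)\,g_{n}^{x_{n}}(\xi_{n}y)\dif y\in[0,\beta],\qquad D=\sum_{n}D_{n}.
\]
Let $\E$ denote integration in $(x,a)$.
The quantity to be estimated is $\E fD\lesssim\alpha\|D\|_{d}$.
Put
\[
I_{j}=\sum_{n_{1}<\dots<n_{j}}\E D_{n_{1}}\cdots D_{n_{j}}.
\]
Since $D_{n}\leq\beta$, we have $\E(D-d\beta)_{+}^{d}\leq d!\,I_{d}$.
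So it suffices to show that $I_{d}^{1/d}\lesssim K^{4}\beta$.
This gives $\|D\|_{d}\lesssim dK^{4}\beta$, and $dK^{5}\lesssim\ell^{11}$.

By Lemma~\ref{lem:weighted} with $\kappa=1$ we have $I_{1}\leq\iint M_{N}g^{x}\lesssim K^{3}\beta$.
Let $2\leq j\leq d$, fix $m=n_{2}<\dots<n_{j}$, and fix $x_{m},a_{m+1},\dots,a_{N'}$.
On $W=Y^{j-1}$ put
\[
H(w)=\prod_{i=2}^{j}H_{n_{i}}^{x_{n_{i}}}\big((a_{m+1}\cdots a_{n_{i}})\inv w_{i}\big),\qquad
\Phi(w)=\prod_{i=2}^{j}g_{n_{i}}^{x_{n_{i}}}(w_{i}).
\]
Then $D_{n_{2}}\cdots D_{n_{j}}=\int H(w)\Phi(\xi_{m}w)\dif w$.
For $n<m$ write $\xi_{m}=\xi_{n}b$, so that $x_{n}=bx_{m}$.
With $\Gamma_{b}=\Phi\otimes g^{bx_{m}}$ we get
\[
E_{m}(D_{n}D_{n_{2}}\cdots D_{n_{j}})\leq\iiint H(w)H_{n}^{bx_{m}}(y)\,A_{n}\Gamma_{b}(bw,y)\dif y\dif w\dif\sigma_{n,m}(b).
\]
Replacing $\sigma_{n,m}$ by $\sigma_{m}$ costs $O(2^{n-m}\int H)$.
Sum over $n\leq m-K$ and apply Lemma~\ref{lem:key} with $\gamma=\beta\Phi$ and with $K$ in place of $k$.
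The sum is
\begin{equation}
\label{eq:step}
\lesssim K^{4}\beta\,E_{m}(D_{n_{2}}\cdots D_{n_{j}})+K^{4}2^{-K}\Big(\int H+\int\Phi\Big).
\end{equation}
Both $\int H$ and $\int\Phi$ have the form $\prod_{i\geq2}q_{n_{i}}(x_{n_{i}})$ with $0\leq q_{n}\leq1$ and $\sum_{n}q_{n}\leq2^{k}$.
The same replacement of measures shows that $\sum_{n<n'}E_{n'}q_{n}(x_{n})\lesssim2^{k}$ for every $n'$.
Sum successively over $n_{2},\dots,n_{j}$.
The expected total of the last bracket in \eqref{eq:step} is at most $(C2^{k})^{d}$ with $C$ absolute, and this is at most $2^{K}\beta^{d}$ by the choice of $K$.
Thus $I_{j}\lesssim K^{4}\beta(I_{j-1}+\beta^{j-1})$, and the claim follows by induction.
\end{proof}

\subsection{Structured weights}
Let $B(G)$ be the real Fourier--Stieltjes algebra.
It consists of the coefficients $\phi(h)=\langle\pi(h)u,v\rangle$ of continuous orthogonal representations on separable Hilbert spaces, with the norm $\|\phi\|_{B}=\inf\|u\|\|v\|$.
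This norm is complete, is invariant under translations, and dominates the supremum norm.

We call a weight $\omega$ \emph{$(\Lambda,\epsilon)$-structured} if $|\omega_{n}|\leq\Lambda$ and $\{1,\dots,N\}$ can be partitioned into at most $\Lambda$ intervals $I$ with the following property.
Either $I$ is a singleton, or there is $\phi$ with $\|\phi\|_{B}\leq\Lambda$ and $\|\omega_{n}-\phi\|_{L^{1}(\sigma_{n})}\leq\epsilon$ for all $n\in I$.
The difference of two structured weights is structured, and the parameters add.

\begin{proposition}
\label{prop:str}
Let $0<\epsilon\leq1/2$, $\Lambda\geq1$ and $2^{k}\geq(\Lambda/\epsilon)^{20}$.
If $\omega$ is $(\Lambda,\epsilon)$-structured, then
\[
\M_{\beta}(\omega)\lesssim\M_{\beta}^{k}(\omega)+\epsilon.
\]
\end{proposition}
\begin{proof}
Fix $Y,g$, and let $\rho=\epsilon/\Lambda$ and $N'=N+k$.
For the singletons $\{n\}$ put $\chi_{n}=1$.
Let $I$ be one of the other intervals and write its function as $\phi(h)=\langle\pi(h)u,v\rangle$ with $\|v\|=1$, $\|u\|\lesssim\Lambda$.
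Let $T_{n}$ be the operators with weight $\phi$.
For $n\in I$ they differ from $T_{n}^{\omega}$ by at most $\epsilon$ on functions bounded by $1$.

\emph{Step 1: stopping times.}
On the path space over $Y$ consider the vector-valued function $\mathbf g=g(y)\pi(\xi)\inv v$.
Let $v_{N'}=E_{N'}\mathbf g$.
In descending order let $v_{n}=v_{n+1}$, unless $\|E_{n}\mathbf g-v_{n+1}\|>\rho$.
In that case let $v_{n}=E_{n}\mathbf g$ and call $n$ a jump.
Let $\theta_{n}(y)$ be the probability, over $a$, of a jump at $n$.
By optional stopping and orthogonality of martingale increments,
$\sum_{n}\int\theta_{n}\leq\rho^{-2}$.

On the $G$-space $G\times Y$ put
\[
\Gamma(c,y)=\phi(c)g(y)=\langle\pi(\xi\inv c)u,\mathbf g\rangle,\qquad
t_{n}=\langle\pi(\xi\inv c)u,v_{n}\rangle.
\]
Since $\xi\inv c$ has level $N'$, the function $t_{n}$ has level $n$ and $t_{n}=E_{n}\Gamma+O(\epsilon)$.
Also $|t_{n}|\lesssim\Lambda$ and $T_{n}g(y)=A_{n}\Gamma(e,y)$.
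Let $e_{n}$ be the indicator of a jump in $[n-k,n+k)$, which has level $n-k$.
Put $\chi_{n}=\ol{e_{n}}$ and $b_{n}(y)=\ol{|t_{n+k}|}(e,y)$.
We claim that
\begin{align}
|T_{n}(g(1-\chi_{n}))|&\leq b_{n}+O(\epsilon),\label{eq:b1}\\
b_{n}&\leq|T_{n}g|+O(\epsilon+\Lambda A_{n}\chi_{n}),\label{eq:b2}\\
|b_{n}-b_{i}|&\lesssim\Lambda\sum_{n\leq j<i}\theta_{j+k}\qquad(n\leq i).\label{eq:b3}
\end{align}
The last bound is immediate.
For the others note that $t_{n-k}=t_{n+k}$ where $e_{n}=0$.
By \eqref{eq:cond},
\[
A_{n}\ol{\Gamma(1-e_{n})}=A_{n}\ol{t_{n+k}(1-e_{n})}+O(\epsilon),
\]
and \eqref{eq:smooth} applied to $\ol{|t_{n+k}|}$ gives \eqref{eq:b1}.
Next let $\varsigma$ be the sign of $t_{n+k}$.
By \eqref{eq:smooth} and \eqref{eq:cond}, consecutive terms in the list
\[
\ol{\varsigma t_{n+k}},\quad A_{n}\ol{\varsigma t_{n+k}},\quad A_{n}\ol{\varsigma t_{n-k}},\quad A_{n}(\ol\varsigma\,\Gamma),\quad\ol\varsigma\,A_{n}\Gamma
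\]
differ by $O(\epsilon+\Lambda A_{n}\chi_{n})$.
This gives \eqref{eq:b2}.

\emph{Step 2: sampling the scales.}
Call $i\in I$ bad for $y$ if $A_{i}\chi_{i}(y)>\rho$.
Let $J=\lceil k\rho^{-3}\Lambda^{2}/\epsilon\rceil$.
Since $\sum_{i\in I}\int\chi_{i}\leq2k\rho^{-2}$, there are at most $J$ bad scales for all $y$ outside a set of measure $O(\epsilon/\Lambda^{2})$.
For $i,j\in I$ put
\[
\theta_{j}'=\theta_{j+k}+1_{j=\max I},\qquad
p_{i}=\min\Big(1,\frac2\rho\sum_{j\in I\cap[i,i+J]}\theta_{j}'\Big).
\]
Let $\Omega_{i}=\{p_{i}>\tau_{i}\}$, where the $\tau_{i}$ are independent and uniform on $(0,1)$.
We claim that for non-exceptional $y$ and all $n\in I$
\begin{equation}
\label{eq:sample}
|T_{n}g|\leq|T_{n}(g\chi_{n})|+2\,\E_{\tau}\max_{i\in I}1_{\Omega_{i}}|T_{i}g|+O(\epsilon).
\end{equation}
This is clear if $p_{n}(y)=1$.
Otherwise let $n'\in I$ be least with $\sum_{j=n}^{n'}\theta_{j}'(y)\geq\rho$.
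Then the indices $j\in(n+J,n']$ contribute at least $\rho/2$ to this sum.
Choose $0\leq\lambda_{j}\leq2\theta_{j}'(y)/\rho$, supported on these indices, with $\sum\lambda_{j}=1$.
Since $p_{i}(y)\geq\sum_{j=i}^{i+J}\lambda_{j}$, we have $\sum_{i=n}^{n'}p_{i}(y)\geq J+1$.
So with probability at least $1/2$ there is a scale $i\in[n,n']$ that is not bad and has $y\in\Omega_{i}$.
For such $i$, \eqref{eq:b2} and \eqref{eq:b3} give $b_{n}(y)\leq|T_{i}g(y)|+O(\epsilon)$.
Together with \eqref{eq:b1} this proves \eqref{eq:sample}.

\emph{Step 3: conclusion.}
We now take all intervals together.
The exceptional sets contribute $O(\epsilon)$ to $\int\max_{n}|T_{n}^{\omega}g|$.
We have $\sum_{n}\int\chi_{n}\leq2k\Lambda\rho^{-2}\leq2^{k}$, so $(\chi_{n})$ is a $k$-cutoff.

Put $\chi_{i}'=A_{i-k}^{*}1_{\Omega_{i}}$, and $\chi_{i}'=0$ on singletons.
The sums that define the $p_{i}$, before truncation at $1$, have total integral $O(\Lambda J\rho^{-3})=O(k\rho^{-9})$.
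So $(\chi_{i}')$ is a $k$-cutoff except with probability $O(2^{-k}k\rho^{-9})=O(\rho)$, and this event contributes $O(\epsilon)$.
Finally, by the $L^{1}$ form of \eqref{eq:smooth} for the functions $\theta_{j+k}$,
\[
\sum_{i}\E_{\tau}\|1_{\Omega_{i}}T_{i}^{\omega}g-T_{i}^{\omega}(g\chi_{i}')\|_{1}
\leq\Lambda\sum_{i}\sup_{h\in S_{i}^{2}}\|p_{i}(h\,\cdot)-p_{i}\|_{1}
\lesssim\Lambda2^{-k}k\rho^{-9}\lesssim\epsilon.
\]
It remains to take the maximum over $n$ in \eqref{eq:sample} and integrate.
\end{proof}

\subsection{A regularity lemma}
\label{sec:reg}
Let $f:X\to[0,1]$ and fix parameters
\[
0<\epsilon\leq1/2,\qquad\delta=\epsilon^{4},\qquad2^{K}\geq\epsilon^{-100},\qquad N'=N+K.
\]
On the path space over $X$ consider the functions of level $n$
\[
Q_{n}(\phi)=E_{n}\big(f-\phi(\xi)\big)^{2}+\delta\|\phi\|_{B},\qquad\phi\in B(G).
\]
Choose a random element $\phi_{n}^{*}\in B(G)$ of level $n$ with $Q_{n}(\phi_{n}^{*})\leq\inf Q_{n}+\delta^{2}$.
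This can be done measurably, using only right translates of countably many functions, because $\|\cdot\|_{B}$ is translation invariant and $L^{2}(\sigma_{n})\times\R$ is separable.
Comparison with $\phi_{n}^{*}\pm\delta\phi$ shows that
\begin{equation}
\label{eq:min}
\big|E_{n}\big((f-\phi_{n}^{*}(\xi))\phi(\xi)\big)\big|\leq2\delta\quad\text{whenever }\|\phi\|_{B}\leq1.
\end{equation}

Let $\phi_{N'}=\phi_{N'}^{*}$.
In descending order let $\phi_{n}=\phi_{n+1}$, unless $Q_{n}(\phi_{n+1})>Q_{n}(\phi_{n}^{*})+\epsilon^{2}$.
In that case let $\phi_{n}=\phi_{n}^{*}$ and call $n$ an \emph{update}.
We also count $N'$ as an update.
Let $\theta_{n}(x)$ be the probability of an update at $n$.

Since $\inf Q_{n}\leq1$, both $Q_{n}(\phi_{n})$ and $Q_{n}(\phi_{n}^{*})$ are at most $2$.
In particular, all these elements of $B(G)$ have norm at most $2/\delta$.
The functions $Q_{n}(\phi_{n+1})$ and $Q_{n+1}(\phi_{n+1})$ have the same integral over $(x,a)$, and each update below $N'$ gains $\epsilon^{2}$.
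This gives the first of the bounds
\begin{equation}
\label{eq:energy}
\sum_{n}\int\theta_{n}\lesssim\epsilon^{-2},\qquad E_{n}\big(\phi_{n}(\xi)-\phi_{n}^{*}(\xi)\big)^{2}\lesssim\epsilon^{2}.
\end{equation}
The second follows from the parallelogram law by comparison with $(\phi_{n}+\phi_{n}^{*})/2$.

For $1\leq n\leq N$ define functions on $X$ by
\[
\psi_{n}=\ol{\phi_{n+K}(\xi)},\qquad r_{n}=f-\ol{\phi_{n-K}^{*}(\xi)}.
\]
Call $n$ \emph{regular} for $x$ if $\sum_{|i-n|\leq K}A_{n}\theta_{i}(x)\leq\epsilon^{2}\delta^{2}$.
Let $\mathbf r_{x}$ be the weight whose $n$-th term is $h\mapsto r_{n}(hx)$ if $n$ is regular for $x$, and zero otherwise.

\begin{lemma}
\label{lem:reg}
These objects have the following properties.
\begin{enumerate}
\item\label{it:size} $|r_{n}|\lesssim\delta\inv$ and $A_{n}r_{n}^{2}\lesssim1$.
\item\label{it:close} If $n$ is regular for $x$, then $A_{n}(f-\psi_{n}-r_{n})^{2}(x)\lesssim\epsilon^{2}$.
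\item\label{it:unif} Let $\chi:G\to[0,1]$ satisfy $|\chi(sh)-\chi(h)|\lesssim2^{-K/2}$ for $s\in S_{n-K}$, $h\in G$.
Then for all $x$ and $\phi\in B(G)$
\[
\Big|\int r_{n}(hx)\chi(h)\phi(h)\dif\sigma_{n}(h)\Big|\lesssim\delta\|\phi\|_{B}.
\]
\item\label{it:str} For $x$ outside a set of measure $\epsilon$, the weight $f_{x}-\mathbf r_{x}$ is $(O(K\epsilon^{-13}),O(\epsilon))$-structured.
\end{enumerate}
\end{lemma}
\begin{proof}
Part \eqref{it:size} follows from $Q_{n-K}(\phi_{n-K}^{*})\leq2$, Jensen's inequality and \eqref{eq:cond}.
For \eqref{it:close} write
\[
f-\psi_{n}-r_{n}=\ol{(\phi_{n-K}^{*}-\phi_{n-K})(\xi)}+\ol{(\phi_{n-K}-\phi_{n+K})(\xi)}.
\]
The first term is handled in the same way, using \eqref{eq:energy}.
The square of the second is $O(\delta^{-2}\sum_{|i-n|\leq K}\theta_{i})$.

In \eqref{it:unif} let $i=n-K$ and write $r_{n}$ as an average over $a$.
For fixed $a$ replace $h$ by $\xi_{i}h$, and then $\chi(\xi_{i}h)$ by $\chi(h)$.
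The error is $O(2^{-K/2}\delta\inv\|\phi\|_{B})$.
Now fix $h,a_{i+1},\dots,a_{N'}$.
The path from the point $\xi_{i}hx$ is at $hx$ at level $i$, and $\phi(\xi_{i}h)$ is a fixed right translate of $\phi$ evaluated at $\xi$.
So \eqref{eq:min} bounds the average over the remaining increments.

For \eqref{it:str} put $\tilde\phi_{n,x}(h)=\ol{\phi_{n+K}(h\xi)}(x)$.
This is an average of right translates of countably many elements of $B(G)$ of norm at most $2/\delta$, so $\|\tilde\phi_{n,x}\|_{B}\leq2/\delta$.
Replacing $\xi_{n+K}$ by $h\xi_{n+K}$ in the definition of $\psi_{n}(hx)$, we get from \eqref{eq:inv} that
\[
\psi_{n}(hx)=\tilde\phi_{n,x}(h)+O(2^{-K}/\delta)\quad\text{for }h\in S_{n}.
\]
Moreover, $|\tilde\phi_{n,x}-\tilde\phi_{n',x}|\lesssim\delta\inv\sum_{n\leq j<n'}\theta_{j+K}(x)$.
So $\{1,\dots,N\}$ splits into at most $1+(\epsilon\delta)\inv\sum_{j}\theta_{j}(x)$ intervals on each of which $\tilde\phi_{n,x}$ varies by $O(\epsilon)$ uniformly.
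Refine this partition by making each irregular scale a singleton.
By \eqref{eq:energy} the mean number of intervals is $O(K\epsilon^{-12})$.
Now use \eqref{it:close} and Markov's inequality.
\end{proof}

\subsection{Uniform weights}
We show that $\mathbf r_{x}$ is negligible in the presence of a cutoff.
The proof applies the Cauchy--Schwarz inequality first on $Y$ and then on $X$.
The first application replaces $g$ by a function built from $\mathbf r_{x}$, and the second brings us to the setting of Lemma~\ref{lem:key}.

\begin{proposition}
\label{prop:unif}
In the setting of Section~\ref{sec:reg}, for $1\leq k\leq K/2$ we have
\[
\int\M_{1}^{k}(\mathbf r_{x})\dif x\lesssim K^{2}\epsilon^{1/2}.
\]
\end{proposition}
\begin{proof}
At the cost of a factor $2K$ we restrict all scales to one residue class modulo $2K$.
Choose $g^{x},\chi_{n}^{x},H_{n}^{x}$ as before, with $H_{n}^{x}=0$ unless $n$ is regular for $x$.
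By \eqref{eq:smooth}, Lemma~\ref{lem:reg}\eqref{it:unif} applies to each function $h\mapsto\chi_{n}^{x}(hy)$.

In descending order, replace $H_{n}^{x}$ by zero wherever $\sum_{m>n}A_{m}^{*}|H_{m}^{x}|>\delta\inv$.
This affects a subset of $Y$ of measure at most $\delta$, so it costs $O(\delta)$ by Lemma~\ref{lem:reg}\eqref{it:size}.
By \eqref{eq:overlap} we now have $\sum_{n}A_{n}^{*}|H_{n}^{x}|\lesssim\delta\inv$ everywhere.
Put
\[
U_{n}^{x}(y)=\chi_{n}^{x}(y)\int H_{n}^{x}(h\inv y)r_{n}(hx)\dif\sigma_{n}(h),\qquad V^{x}=\sum_{n}|U_{n}^{x}|\lesssim\delta^{-2}.
\]
For $u\in L^{2}(Y)$, Lemma~\ref{lem:reg}\eqref{it:size} gives $\int V^{x}|u|\lesssim\int(Mu^{2})^{1/2}\lesssim\|u\|_{2}$.
Thus $\|V^{x}\|_{2}\lesssim1$.
The linearized expression equals $\int g^{x}\sum_{n}U_{n}^{x}$, so it suffices to prove that
\begin{equation}
\label{eq:goal}
\int\Big\|\sum_{n}U_{n}^{x}\Big\|_{2}^{2}\dif x\lesssim K^{2}\epsilon.
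\end{equation}

\emph{Step 1: expanding the squares.}
Lemma~\ref{lem:reg}\eqref{it:unif}, applied to coefficients of the representation on $L^{2}(Y)$, gives $\|U_{n}^{x}\|_{2}\lesssim\delta\|H_{n}^{x}\|_{2}$.
So the diagonal terms in \eqref{eq:goal} contribute $O(\delta^{2})$.
Put
\[
g_{m}^{x}=\chi_{m}^{x}\sum_{i<m}U_{i}^{x},\qquad D_{m}(x,h)=\int H_{m}^{x}(y)g_{m}^{x}(hy)\dif y,
\]
and note that $|g_{m}^{x}|\leq V^{x}$.
For fixed $x$, the off-diagonal terms add up to
\[
2\sum_{m}\int r_{m}(hx)D_{m}(x,h)\dif\sigma_{m}(h).
\]
By Lemma~\ref{lem:reg}\eqref{it:close}, replacing $r_{m}$ by $f-\psi_{m}$ costs $O(\epsilon\int(M(V^{x})^{2})^{1/2})=O(\epsilon)$.
After integration in $x$ we are left with
\[
\sum_{m}\int\ol{(f-\phi_{m+K}(\xi))}\,\Delta_{m},\qquad\Delta_{m}(x)=\int D_{m}(h\inv x,h)\dif\sigma_{m}(h).
\]
For each $(x,a)$, group the indices $m$ according to the least update at or above $m+K$, and apply the Cauchy--Schwarz inequality.
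The sum of $(f-\phi_{n}^{*}(\xi))^{2}$ over the updates $n$ has integral $O(\epsilon^{-2})$, by \eqref{eq:energy} and $Q_{n}(\phi_{n}^{*})\leq2$.
So the last display is $O(\epsilon\inv\Sigma^{1/2})$, where
\[
\Sigma=\sum_{n,m}\int p_{n,m}\Delta_{n}\Delta_{m}
\]
and $p_{n,m}(x)$ is the probability that $n$ and $m$ fall in the same group.
Since $\delta=\epsilon^{4}$, it remains to show that $\Sigma\lesssim K^{4}\delta$.

\emph{Step 2: uniformity of the functions $g_{n}^{x}$.}
We claim that for all $x,x'$ and $m$ there is a function $\Gamma=\Gamma_{m}^{x,x'}\geq0$ on $Y\times Y$ such that
\begin{gather}
|A_{n}(g_{m}^{x}\otimes g_{n}^{x'})|\leq A_{n}\Gamma+O(\delta)\quad\text{for all }n,\label{eq:g1}\\
\int\Gamma(w,y)\dif y\leq\gamma^{x}(w):=C\delta\big(1+(M(V^{x})^{2})^{1/2}(w)\big),\label{eq:g2}\\
\iint\Gamma\lesssim\delta^{-3}\int\chi_{m}^{x},\label{eq:g3}
\end{gather}
with $C$ absolute.
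Write $\Phi=g_{m}^{x}$ and take
\[
\Gamma=\sum_{i}A_{i+K}|R_{i}|,\qquad
R_{i}(w,y)=H_{i}^{x'}(y)\int r_{i}(hx')\chi_{i}^{x'}(hy)\Phi(hw)\dif\sigma_{i}(h).
\]
Then \eqref{eq:g3} is clear.
For $i\leq n-2K$ the function $A_{n}(\Phi\otimes\chi_{n}^{x'}U_{i}^{x'})$ takes at $(w,y)$ the value
\[
\iint\Phi(cw)\chi_{n}^{x'}(cy)\chi_{i}^{x'}(cy)H_{i}^{x'}(h\inv cy)r_{i}(hx')\dif\sigma_{n}(c)\dif\sigma_{i}(h).
\]
Replace $c$ by $hc$, and then $\chi_{n}^{x'}(hcy)$ by $\chi_{n}^{x'}(cy)$.
The result is bounded in absolute value by $A_{n}|R_{i}|$, which we replace by $A_{n}A_{i+K}|R_{i}|$.
By \eqref{eq:inv} and \eqref{eq:smooth}, each of the three replacements costs $O(2^{i+K-n}\delta^{-3})$.
Summing over $i$ gives \eqref{eq:g1}.

For \eqref{eq:g2} let $s$ be the density of $\sigma_{i+K}$.
Then
\[
\int A_{i+K}|R_{i}|(w,y)\dif y=\iint|R_{i}(cw,y)|s(c)\dif c\dif y.
\]
For fixed $w,y$ and suitable signs $\varsigma(c)$, the integral in $c$ equals
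\[
|H_{i}^{x'}(y)|\int r_{i}(hx')\chi_{i}^{x'}(hy)\Big(\int\Phi(hcw)\varsigma(c)s(c)\dif c\Big)\dif\sigma_{i}(h).
\]
Replacing $s(c)$ by $\sqrt{s(hc)s(c)}$ changes the bracket by $O(2^{-K}\delta^{-2})$.
The bracket then becomes a coefficient of the left regular representation, with norm at most $(A_{i+K}\Phi^{2}(w))^{1/2}$.
Apply Lemma~\ref{lem:reg}\eqref{it:unif} and use $\sum_{i}|H_{i}^{x'}|\leq1$.
This proves \eqref{eq:g2}.

Note that $\gamma^{x}\lesssim\delta\inv$.
By the remark after Lemma~\ref{lem:weak},
\begin{equation}
\label{eq:gamma}
\sum_{m}\int|H_{m}^{x}|A_{m}\gamma^{x}\leq\int M\gamma^{x}\lesssim\|\gamma^{x}\|_{3/2}\lesssim\delta.
\end{equation}

\emph{Step 3: the bound for $\Sigma$.}
By the Cauchy--Schwarz inequality,
\[
\int\Delta_{m}^{2}\leq\iint D_{m}(x,h)^{2}\dif\sigma_{m}(h)\dif x
=\int\langle H_{m}^{x}\otimes H_{m}^{x},A_{m}(g_{m}^{x}\otimes g_{m}^{x})\rangle\dif x.
\]
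These terms add up to $O(\delta)$ by \eqref{eq:g1}, \eqref{eq:g2} and \eqref{eq:gamma}.
For $n<m$ we have
\[
\int p_{n,m}\Delta_{n}\Delta_{m}=\iiint p_{n,m}(cx)D_{n}(h\inv cx,h)D_{m}(x,c)\dif\sigma_{m}(c)\dif\sigma_{n}(h)\dif x.
\]
Replace $c$ by $hb$, with $b$ distributed according to $\sigma_{m}$.
This costs $O(2^{n-m}\delta^{-4}\iint|H_{m}^{x}|)$.
Next, $p_{n,m}$ is the average of a function of level $n+K$, so $p_{n,m}(hbx)=p_{n,m}(bx)+O(2^{-K})$.
Since $\sum_{n}\sup_{h}|D_{n}(x,h)|\lesssim\delta^{-2}$, the errors add up to $O(2^{-K}\delta^{-4})$.
The integral in $h$ is now
\begin{multline*}
\int D_{n}(bx,h)D_{m}(x,hb)\dif\sigma_{n}(h)\\
=\iint H_{m}^{x}(w)H_{n}^{bx}(y)\,A_{n}(g_{m}^{x}\otimes g_{n}^{bx})(bw,y)\dif y\dif w.
\end{multline*}
Sum over $n<m$ and use \eqref{eq:g1} together with $|g_{m}^{x}\otimes g_{n}^{bx}|\lesssim\delta^{-4}$.
Up to $O(\delta)$, the off-diagonal part of $\Sigma$ is bounded by a multiple of the integral in $x$ of
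\[
\sum_{m}\iiint|H_{m}^{x}(w)|\min\big(\delta^{-4},M_{m-K}\Gamma_{m}^{x,bx}(bw,y)\big)\dif y\dif w\dif\sigma_{m}(b).
\]
Rescale by a constant multiple of $\delta^{4}$ and apply Lemma~\ref{lem:key} with $K$ in place of $k$.
By \eqref{eq:g2}, \eqref{eq:g3} and \eqref{eq:gamma}, the sum is
\[
\lesssim K^{4}\delta+K^{4}2^{-K}(\delta^{-4}+\delta^{-3}2^{k})\lesssim K^{4}\delta.
\qedhere
\]
\end{proof}

The three propositions combine by telescoping.

\begin{proof}[Proof of Theorem~\ref{thm:max}]
By Lemma~\ref{lem:absorb} and monotone convergence it suffices to bound $\int\M_{\beta}(f_{x})\dif x$ independently of $N$.
Let $\mathbf r_{x}^{l}$ be the weight from Section~\ref{sec:reg} with $\epsilon=2^{-l}$ and $K=600l$.
By Lemma~\ref{lem:reg}\eqref{it:str}, for $x$ outside a set of measure $O(2^{-l})$ both $f_{x}-\mathbf r_{x}^{l}$ and $\mathbf r_{x}^{l}-\mathbf r_{x}^{l+1}$ are $(O(l2^{13l}),O(2^{-l}))$-structured.
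On the exceptional set their seminorms are $O(1)$ by Lemma~\ref{lem:reg}\eqref{it:size}.
If $l$ exceeds an absolute constant, Propositions~\ref{prop:str} and~\ref{prop:unif} apply with $k=300l$ and give
\begin{align*}
\int\M_{\beta}(f_{x}-\mathbf r_{x}^{l})\dif x&\lesssim\int\M_{\beta}^{300l}(f_{x})\dif x+l^{2}2^{-l/2},\\
\int\M_{\beta}(\mathbf r_{x}^{l}-\mathbf r_{x}^{l+1})\dif x&\lesssim l^{2}2^{-l/2}.
\end{align*}
Once $2^{300l}\geq N$ we have $\M_{\beta}\leq\M_{1}^{300l}$, so $\int\M_{\beta}(\mathbf r_{x}^{l})\dif x\to0$ by Proposition~\ref{prop:unif}.
Sum over $l\geq l_{0}$, where $l_{0}=3\log_{2}(1/\alpha\beta)+O(1)$.
We obtain
\[
\int\M_{\beta}(f_{x})\dif x\lesssim\int\M_{\beta}^{300l_{0}}(f_{x})\dif x+\alpha\beta,
\]
and Proposition~\ref{prop:few} finishes the proof.
\end{proof}

\section{Return times theorem}
We use \cite[Theorem 1.3]{ZK} in the following form.
If $(F_{n})$ is a tempered strong F\o{}lner sequence, $X$ is ergodic and $f\in L^{\infty}(X)$, then for a.e.\ $x$ the following holds: for every system $Y$ and every $g\in L^{\infty}(Y)$ the averages $\E_{h\in F_{n}}f(hx)g(hy)$ converge for a.e.\ $y$.

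\begin{proof}[Proof of Theorem~\ref{thm:rtt}]
After discarding finitely many $F_{n}$, Theorem~\ref{thm:max} holds with $(F_{n})$ in place of $(P_{m})$.
In this proof the implied constants may depend on the domination constant.

Let $X_{0}=\{|f|\leq1\}$ and $X_{i}=\{2^{i-1}<|f|\leq2^{i}\}$ for $i\geq1$, and let $\alpha_{i}$ be the measure of $X_{i}$.
Distinguishing the cases $\alpha_{i}\leq4^{-i}$ and $\alpha_{i}>4^{-i}$, we see that
\[
\sum_{i}2^{i}\alpha_{i}\log^{11}(2/\alpha_{i})<\infty,
\]
where terms with $\alpha_{i}=0$ vanish.
Let $m_{i,s}(x)$ be the integrand in Theorem~\ref{thm:max} for the function $1_{X_{i}}$, the sequence $(F_{n})$ and $\beta=2^{-s}$.
Put
\[
C_{i}(x)=\sum_{s\geq0}2^{s}(s+1)^{-13}m_{i,s}(x).
\]
Then $\int C_{i}\lesssim\alpha_{i}\log^{11}(2/\alpha_{i})$.
Let $\tilde X$ consist of the points $x$ at which $\sum_{i}2^{i}C_{i}(x)<\infty$ and the bounded return times theorem holds for all truncations $f^{R}=f1_{\{|f|\leq2^{R}\}}$, $R=1,2,\dots$.
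This set has full measure.

Let $x\in\tilde X$ and $g\in L\log^{13}L(Y)$.
Define $Y_{j}$, $\beta_{j}$ and $g^{R}$ in the same way as for $f$, so that $\sum_{j}2^{j}\beta_{j}\log^{13}(2/\beta_{j})<\infty$.
Then
\begin{multline*}
\int\sup_{n}\E_{h\in F_{n}}\big|f(hx)g(hy)-f^{R}(hx)g^{R}(hy)\big|\dif y\\
\lesssim\sum_{\max(i,j)>R}2^{i}C_{i}(x)\,2^{j}\beta_{j}\log^{13}(2/\beta_{j}),
\end{multline*}
and the right-hand side tends to zero as $R\to\infty$.
The averages formed with $f^{R}$ and $g^{R}$ converge for a.e.\ $y$.
Hence so do the averages formed with $f$ and $g$.
\end{proof}

\end{document}
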